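\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ka}{\kappa}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Eu}{\operatorname{Eu}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\ini}{\operatorname{in}}
\numberwithin{equation}{section}

\begin{document}

\title[B\'ezout and Chevalley estimates at general points]
{B\'ezout and Chevalley estimates at general points of an analytic mapping}
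\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Chevalley function, B\'ezout's theorem, zero estimate, o-minimal structure}

\begin{abstract}
We prove a B\'ezout theorem near a general point of an arbitrary real-analytic or o-minimal mapping. Polynomial equations of degree $k$ in the components of the mapping have at most $Ck^d$ nondegenerate solutions there, where $d$ is the dimension of the Zariski closure of the image. The exponent is optimal. The same bound holds for Betti numbers, and for complex intersection multiplicities. We also find the exact order of growth of the generic Chevalley function of every mapping of Osgood type.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a connected open subset of $\K^m$ ($\K=\R$ or $\C$), and let $\vp\colon M\to\K^n$ be a nonconstant analytic mapping, of generic rank $r$. Let $X$ be the Zariski closure of $\vp(M)$, and let $d=\dim X$. Thus $d\geq r$ is the transcendence degree of the components of $\vp$. For $a\in M$ and $k\geq1$, set
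\[
\omega(a,k)\ :=\ \max\{\ord_a(P\circ\vp)\colon\ P\in\K[y_1,\dots,y_n],\ \deg P\leq k,\ P\circ\vp\not\equiv0\}\ .
\]

This is a Chevalley function in disguise. The \emph{Chevalley function} $l_{\Phi^*}(p,k)$ of an analytic mapping $\Phi$ at a point $p$ is the least $l$ with the following property: a formal series whose pull-back has order $>l$ is congruent, modulo formal relations, to a series of order $>k$. Consider the mapping \emph{of Osgood type}
\[
\Phi\colon\ \K\times M\to\K^{n+1},\qquad \Phi(t,x)=(t,t\vp(x))\ .
\]
(Osgood's example is $\vp(x)=(x,xe^x)$.) A series with homogeneous parts $F_j$ pulls back to $\sum t^jF_j(1,\vp(x))$, and there is no cancellation between these terms. Hence
\begin{equation}\label{eq:cone}
l_{\Phi^*}((0,a),k)\ =\ k+\omega(a,k)\ .
\end{equation}

By a theorem of Izumi \cite{Iz1}, the Chevalley function has a linear bound precisely when the mapping is regular in Gabrielov's sense. Uniformity of that bound is the subject of Adamus, Bierstone and Milman \cite{ABM}, who work with the \emph{generic} Chevalley function along a submanifold of the source. The mapping $\Phi$ is regular only if $d=r$, that is, if $\vp(M)$ is essentially algebraic. Our subject is the transcendental case $d>r$. We ask how high an order of vanishing, how large a multiplicity, and how many solutions can be produced by equations of degree $k$ in $\vp$.

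No bound holds at all points, or on all compact sets. Gwo\'zdziewicz, Kurdyka and Parusi\'nski \cite{GKP} showed that the number of solutions can exceed any given function of $k$ infinitely often. Basu, Lerario and Natarajan \cite{BLN} did the same for Betti numbers, and showed that the offending polynomials have small probability. The known estimates in several variables rely mostly on differential equations for $\vp$. Khovanskii \cite{Kh} bounded the number of real solutions for Pfaffian functions, and conjectured a local bound for Noetherian functions. In the Noetherian case, Gabrielov and Khovanskii \cite{GK} bounded the multiplicity of an isolated solution by $O(k^{2n})$, and Binyamini and Novikov \cite{BN} bounded the number of solutions born in a Noetherian deformation, with an exponent $n^{O(m)}$. For arbitrary $\vp$, Wronskians give $\omega(a,k)=O(k^d)$ at a general point \cite{Iz2}, and they bound the number of nearby zeros when $m=1$.

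We show that, at a general point, no differential equation is needed in any dimension. A \emph{system of degree} $k$ means an equation $P\circ\vp=0$, where $P=(P_1,\dots,P_m)$ and the $P_i$ are polynomials of degree $\leq k$. A solution is \emph{nondegenerate} if the Jacobian of $P\circ\vp$ does not vanish there.

\begin{theorem}\label{thm:main1}
Let $\K=\R$. Suppose that $\vp$ is either analytic, or definable in an o-minimal expansion of the real field. There is a constant $C$, depending only on $m$ and $X$, with the following property. For every $k\geq1$, there is a closed nowhere dense subset $\Sigma_k$ of $M$ (subanalytic or definable, respectively) such that each point of $M\setminus\Sigma_k$ has a neighbourhood $U$ in which:
\begin{enumerate}
\item every system of degree $k$ has at most $Ck^d$ nondegenerate solutions;
\item for every closed ball $B\subset U$, and every $Z\subset\R^n$ defined by polynomial equations of degree $\leq k$, the sum of the Betti numbers of $B\cap\vp^{-1}(Z)$ is at most $Ck^d$.
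\end{enumerate}
\end{theorem}

The neighbourhood depends on $k$, but not on the equations. The bound (1) is sharp, up to the constant, for \emph{every} analytic $\vp$ of generic rank $m$ and every $U$ (Remark \ref{rem:sharp}). Lemma \ref{lem:volume} gives a quantitative version: the centres of the balls of radius $\rho$ in which the bound fails occupy, locally, a volume $O(\rho)$.

For $\K=\C$, we say that a property holds at a \emph{general point} if it holds outside a countable union of proper closed analytic subsets of $M$.

\begin{theorem}\label{thm:main2}
Let $\K=\C$. There is a constant $C$, depending only on $m$ and $X$, such that the following holds at a general point $a$. For all $k\geq 1$, if $a$ is an isolated solution of a system of degree $k$, then its multiplicity is at most $Ck^d$.
\end{theorem}

The order of vanishing of a single polynomial can be much smaller than $k^d$. Let $\K=\C$. Consider holomorphic submersions $\sigma\colon U\to\C^p$ with connected fibres, where $U\subset M$ is open and nonempty, and $1\leq p\leq m$. Let $e(\sigma)$ be the largest dimension of the Zariski closures of the sets $\vp(\sigma^{-1}(w))$, and put
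\[
\theta(\vp)\ :=\ \max_{\sigma}\ \frac{d-e(\sigma)}{p}\ .
\]
This is a rational number, and $\theta(\vp)\le d$. The fibres of $\vp$ itself give $\theta(\vp)\geq d/r\geq1$.

\begin{theorem}\label{thm:main3}
Let $\K=\C$ and $\theta=\theta(\vp)$. There exists $c>0$ such that, at a general point $a$,
\[
c\,k^{\theta}\ \leq\ \omega(a,k)\ \leq\ d^2(\deg X)\,k^{\theta}\ ,
\]
for all $k\geq1$. In particular, the generic Chevalley function of $\Phi$ along $\{0\}\times M$ has exact order of growth $k^\theta$.
\end{theorem}

The real case follows by complexification. Theorem \ref{thm:main3} computes Izumi's transcendency index $\limsup_k\log\omega(a,k)/\log k$ at a general point, for which \cite{Iz2} gives the upper bound $d$. Every rational number $\geq1$ occurs (Remark \ref{rem:examples}).

The three proofs begin in the same way. If a bound fails at every point $x$ of an open set, then there is a family of bad polynomials $P_x$. We exchange the roles of $x$ and $z$ in $P_x(\vp(z))$, so that $x$ becomes the unknown. The transcendental functions $\vp(z)$ are then merely \emph{parameters}, on which the equations depend polynomially.

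After this exchange, we can adapt known methods. For Theorem \ref{thm:main1}, we use Khovanskii's form of Rolle's theorem \cite{Kh}, summed over a fine grid, and Milnor's argument for Betti numbers \cite{Mi}. For Theorem \ref{thm:main2}, we use the idea of Gabrielov and Khovanskii of expressing a multiplicity by Euler characteristics of Milnor fibres \cite{Ga,GK}, and we estimate these by polar varieties, as does Binyamini \cite{Bi}. For Theorem \ref{thm:main3}, we differentiate with respect to $x$, as in Ein, K\"uchle and Lazarsfeld \cite{EKL}, and use a chain of ideals as in Philippon's zero estimate \cite{Ph}. (See \cite{AI} for related results on algebraic varieties.)

\begin{remark}
None of the theorems holds at every point. Let $\vp=(x_1,x_2,\sum_jQ_j)$, where $Q_j$ is the polynomial $\operatorname{Re}(x_1+ix_2)^{n_j}$ and $n_j$ increases rapidly. Then $y_3-\sum_{i\leq j}Q_i(y_1,y_2)$ has degree $n_j$. Its pull-back has order $n_{j+1}$ at $0$, and has $2n_{j+1}$ simple zeros on every small circle about $0$. So the generic Chevalley function of a submanifold does not control the Chevalley function at its special points, even if the ideal of relations is constant. In particular, the integer $p$ in \cite[Lemma 4.3]{ABM} (as numbered in the 2005 preprint) has to depend on $k$. We use no result of \cite{ABM}.
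\end{remark}

\begin{remark}
If $\K=\C$, we can apply Theorem \ref{thm:main1} to real and imaginary parts. This bounds the number of isolated solutions near a general point, counted with multiplicity, by $Ck^{2d}$, even for systems that degenerate to one with nonisolated solutions. This is a bound of the kind conjectured by Khovanskii, for all analytic functions but at general points. We do not know whether $2d$ can be replaced by $d$ here.
\end{remark}

\section{Techniques}

\subsection{Multidegrees}
Let $\ka=(\ka_1,\dots,\ka_n)$ be a tuple of positive integers, and write $[\ka]:=\ka_1\cdots\ka_n$. A polynomial has \emph{multidegree} $\leq\ka$ if its degree in each $y_i$ is at most $\ka_i$. By B\'ezout's theorem in $(\mathbb P^1)^n$, applied to $n$ generic linear combinations, any family of such polynomials has at most $n!\,[\ka]$ isolated common zeros in $\C^n$ \cite[\S\S8.4, 12.2]{Fu}.

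\begin{lemma}\label{lem:noether}
After a linear change of coordinates in $\K^n$, there exists $D$ such that every polynomial of degree $\leq k$ agrees on $X$ with one of multidegree $\leq\ka=(k,\dots,k,D,\dots,D)$, where $k$ occurs $d$ times. Thus $[\ka]=D^{n-d}k^d$.
\end{lemma}

\begin{proof}
Apply Noether normalization to the projective closure of $X$. In generic linear coordinates, each $y_i$, $i>d$, satisfies on $X$ an equation in $y_1,\dots,y_d,y_i$ that is monic in $y_i$, and whose total degree equals its degree in $y_i$. Division by these equations does not increase total degrees.
\end{proof}

\subsection{Definable sets}
We use the basic properties of o-minimal structures \cite{vdD,DM}: definable choice, $\cC^q$ cell decomposition for finite $q$, and the uniform bound on the number of connected components in a definable family. The restriction of an analytic function to a relatively compact ball is definable in the o-minimal structure of globally subanalytic sets.

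An \emph{$N$-cube} means one of the $N^m$ open cubes of side $1/N$ in the usual subdivision of $[0,1]^m$. The following lemma is well known.

\begin{lemma}\label{lem:cubes}
Let $\{E_s\}$ be a definable family of subsets of $\R^m$ of dimension $<m$. Then $E_s$ meets the closures of $O(N^{m-1})$ of the $N$-cubes, uniformly in $s$.
\end{lemma}

\begin{proof}
It is enough to count the cubes of a translated grid covering $[0,1]^m$, so we can assume that no vertex lies in $E_s$. Given a closed cube that meets $E_s$, take a face of least dimension that meets $E_s$, and let $H$ be its affine span. Then $\dim H\geq1$. Since $E_s$ misses the boundary of the face, the face contains a connected component of $E_s\cap H$. There are $O(N^{m-1})$ spaces $H$, each $E_s\cap H$ has a bounded number of components, and each component lies in at most $2^m$ closed cubes.
\end{proof}

\subsection{Specialization of constructible functions}
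This subsection is needed only for Theorem \ref{thm:main2}. Let $W$ be a complex manifold, let $t$ be the coordinate of $\C$, and let $f$ be an analytically constructible function on $W\times\C$. The \emph{specialization} of $f$ at $p\in W$ is the integral with respect to Euler characteristic
\[
\psi f(p)\ :=\ \int_{B}f(\cdot,t)\,d\chi\ ,
\]
where $B$ is a small ball about $p$, and $t\neq0$ is much smaller than its radius. We use two standard properties (see \cite{Ve} and \cite[Chapters 2, 4]{Sc}).
\begin{enumerate}
\item[(S1)] Specialization commutes with direct image by a holomorphic mapping $W\to W'$, if the induced mapping to $W'\times\C$ is proper on the support of $f$.
\item[(S2)] Take a Whitney stratification of $W\times\C$ that is compatible with $f$ and $\{t=0\}$, and satisfies Thom's condition for $t$. If a submanifold $V\times\C$ is transverse at $(p,0)$ to the stratum through this point, then $\psi f(p)=\psi(f|_{V\times\C})(p)$.
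\end{enumerate}
Stratifications as in (S2) exist, and can be taken compatible with any given closed analytic subset \cite{Hi}.

Let $Z\subset\C^n$ be an algebraic set of pure dimension. Let $\Eu_Z$ be its local Euler obstruction, and $T^*_Z\subset\C^n\times\C^n$ its conormal variety. Let $\pd_i(Z)$ be the number of points $(y,\eta)\in T^*_Z$ such that $y$ lies in a generic affine subspace of codimension $i$, and $\eta$ lies in a generic affine subspace of dimension $i$. Put $\pd(Z):=\sum_{i=0}^n\pd_i(Z)$.

\begin{lemma}\label{lem:polar}
Let $Z\subset\C^n\times\C$ be algebraic, and let $f$ be a constructible function. Suppose that, for small $t\neq0$, the fibre $Z_t$ has pure dimension and $f(\cdot,t)=\Eu_{Z_t}$. Then $|\psi f(b)|\leq\pd(Z_t)$, for all $b\in\C^n$ and small $t\neq0$.
\end{lemma}

\begin{proof}
By Sabbah's specialization theorem \cite[\S4]{Sa}, the cycles $[T^*_{Z_t}]$ tend to a cycle $\sum m_j[T^*_{Y_j}]$, where the $Y_j$ are irreducible and $m_j>0$, and $\psi f=\sum\pm m_j\Eu_{Y_j}$. By the formula of L\^e and Teissier \cite{LT}, $\Eu_{Y_j}(b)$ is the alternating sum of the multiplicities at $b$ of the generic polar varieties of $Y_j$. The polar variety of dimension $i$ has degree at most $\pd_i(Y_j)$, so that $|\Eu_{Y_j}(b)|\leq\pd(Y_j)$. Finally, $\sum m_j\pd_i(Y_j)\leq\pd_i(Z_t)$, because isolated intersections with the limit cycle persist for small $t$.
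\end{proof}

\section{Equations with polynomial parameters}

In this section, $F(x,y)=(F_1,\dots,F_m)$ is polynomial of multidegree $\leq\ka$ in $y\in\K^n$, with coefficients that are functions of $x\in\K^m$. We regard $x$ as the unknown. The point is that the main terms of our estimates do not depend on the coefficients.

\subsection{Real solutions}
Set $C_0=C_0(m,n):=(2m+2)^n\,n!\,2^{n^2}$.

\begin{lemma}\label{lem:rolle}
Let $\{\Omega_s\}$ be a definable family of open subsets of $\R^m$. Let $F_s\colon\Omega_s\times\R^n\to\R^m$ be a definable family of mappings as above, with coefficients of class $\cC^{n+1}$ in $x$. Then there exists $C'$ with the following property. For all $s$ and $N$, every set $\cQ$ of $N$-cubes contained in $\Omega_s$, and every choice of points $y_Q\in\R^n$,
\[
\sum_{Q\in\cQ}\#\{\text{nondegenerate zeros of }F_s(\cdot,y_Q)\text{ in }Q\}\ \leq\ C_0[\ka]\,\#\cQ+C'N^{m-1}\ .
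\]
\end{lemma}

\begin{proof}
We remove the equations $y_j=\text{const}$ one at a time. Consider triples $(G,I,j)$, where $I\subset\{1,\dots,m\}$, $0\leq j\leq n$, and $G=(G_1,\dots,G_q)$ is a definable $\cC^{j+1}$ mapping on $\Omega_s\times\R^n$, polynomial in $y$, with $q+\#I+j=m+n$. Let $\nu_Q(\ve,c)$ be the number of nondegenerate solutions in $Q\times\R^n$ of
\[
G(x,y)=\ve\ ,\qquad (y_1,\dots,y_j,x_I)=c\ ,
\]
and set
\[
S(G,I,j)\ :=\ \max_{\ve}\ \sum_{Q\in\cQ}\ \max_c\ \nu_Q(\ve,c)\ .
\]
This is finite, by o-minimality. Note that $c$ can vary with $Q$, but $\ve$ cannot. The sum in the lemma is at most $S(F_s,\emptyset,n)$.

Suppose that $j\geq1$. Put $H:=(G,y_1,\dots,y_{j-1},x_I)$. Let $\xi$ be the vector field given by $\xi(f)=\det\partial(H,f)/\partial(x,y)$, and let $J:=\xi(y_j)$. We claim that
\begin{equation}\label{eq:rolle}
\begin{aligned}
S(G,I,j)\ \leq\ &S((G,J),I,j-1)+S((G,|y|^2),I,j-1)\\
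&+2\sum_{i\notin I}S(G,I\cup\{i\},j-1)\ .
\end{aligned}
\end{equation}

Choose $\ve$ and constants $c_Q$ that realize $S(G,I,j)$. Let $b_Q$ be the entry of $c_Q$ that prescribes $y_j$, and let $c'_Q$ consist of the other entries. Nondegenerate solutions persist under small changes of the constants. By the theorems of Sard and Fubini, we can therefore assume that $(\ve,c'_Q)$ is a regular value of $H$, for every $Q$. Then $\Gamma_Q:=\{H=(\ve,c'_Q)\}$ is a closed one-dimensional submanifold of $Q\times\R^n$, oriented by $\xi$. We can assume also that $b_Q$ is a regular value of $y_j|_{\Gamma_Q}$, so that all solutions are nondegenerate.

Choose $R>0$ and closed boxes $Q'\subset Q$ such that the solutions on $\Gamma_Q$ lie in the interior of $D_Q:=Q'\times\{|y|^2\leq R\}$. Choose $\delta>0$ smaller than $|J|$ at every solution. We take the same $R$ and $\delta$ for all $Q$. We can arrange that $\delta$, $R$, and the endpoints of the $i$th side of $Q'$ ($i\notin I$) are regular values on $\Gamma_Q$ of $J$, $|y|^2$, and $x_i$, respectively.

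From each solution, follow $\Gamma_Q$ in the positive direction until we first reach a solution or the boundary of $D_Q$. In the first case, $J$ has opposite signs at the two ends of the arc, so $J=\delta$ at some point of it. In the second case, we reach a point where $|y|^2=R$, or where some $x_i$, $i\notin I$, takes one of two given values. In each case, we get a nondegenerate solution of a system counted on the right-hand side of \eqref{eq:rolle}. The arcs, with their initial points removed, are disjoint. This proves the claim.

Applying \eqref{eq:rolle} $n$ times, we bound $S(F_s,\emptyset,n)$ by a sum of at most $(2m+2)^n$ terms $S(G,I,0)$. Each such $G$ is given by a fixed formula in $y$ and the derivatives of $F_s$. Hence it is definable in $s$, and independent of $N$ and $\cQ$. By induction, the sum of the multidegrees of $G_1,\dots,G_q$ is at most $2^q\ka$.

If $\#I=m$, then $x$ is fixed, and we have $n$ polynomial equations in $y$, of multidegree $\leq2^n\ka$. Therefore $S(G,I,0)\leq n!\,2^{n^2}[\ka]\,\#\cQ$.

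If $\#I<m$, then all nondegenerate solutions lie in $\{G=\ve,\ \operatorname{rank}dG=q\}$, which is a manifold of dimension $\#I$. The projections of these manifolds to $\R^m$ form a definable family, with parameters $(s,\ve)$, of sets of dimension $<m$. By Lemma \ref{lem:cubes}, only $O(N^{m-1})$ cubes contribute to $S(G,I,0)$. Each contribution is bounded uniformly, by o-minimality. The lemma follows.
\end{proof}

\subsection{Complex multiplicities}
The \emph{multiplicity} at $x$ of a holomorphic germ $f\colon(\C^m,x)\to\C^m$ is $\dim\mathcal O_x/(f_1,\dots,f_m)$. At an isolated zero, it equals the local topological degree.

\begin{lemma}\label{lem:euler}
Let $U\subset\C^m$ be open and nonempty. Suppose that $\vp\colon U\to\C^n$ and the coefficients of $F$ are holomorphic on $U$, and that $F(\cdot,\vp(a))$ has multiplicity $\mu<\infty$ at $a$, for every $a\in U$. Then $\mu\leq C_1[\ka]$, where $C_1$ depends only on $m$ and $n$.
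\end{lemma}

\begin{proof}
Let $J^\ell$ be the space of $\ell$-jets at a point of mappings $\C^m\to\C^m$. The $\ell$-jet determines the minimum of the multiplicity and $\ell+1$. This defines a constructible function $\nu_0$ on $J^\ell$. The codimension of $\{\nu_0=\ell+1\}$ tends to infinity with $\ell$ (\cite[Chapters VII, VIII]{To}; see also \cite{GK}). Fix $\ell$ so that it exceeds $n$. Fix an algebraic Whitney stratification $\{S\}$ of $J^\ell$, with connected strata, compatible with $\nu_0$. Write $\nu_0=\sum_Sc_S\Eu_{\overline S}$. These data depend only on $m$ and $n$.

Let $G\colon\C^m\to\C^m$ be a polynomial mapping of degree $\leq\ell$ with rational coefficients. Let $\nu_G(x,y,t)$ be the minimum of $\mu+1$ and the multiplicity of $F(\cdot,y)+tG$ at $x$. Stratify $U\times\C^n\times\C$ as in (S2) for $\nu_G$, compatibly with $\Gamma:=\{(x,\vp(x),0)\}$. For $a$ in a dense open subset of $U$, the stratum through $(a,\vp(a),0)$ is open in $\Gamma$, so it is transverse to $\{x=a\}$. By Baire's theorem, we can fix a point $a$ that has this property for every $G$. Put $b=\vp(a)$.

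Near $(a,b,0)$, the projection to $(y,t)$ is finite on the support of $\nu_G$. The direct image of $\nu_G$ is the constant $\mu$, by conservation of the number of zeros. Therefore (S1) and (S2) give
\begin{equation}\label{eq:mu}
\mu\ =\ \psi\nu_G(a,b)\ =\ \psi(\nu_G|_{x=a})(b)\ .
\end{equation}

The right-hand side is an algebraic invariant. Let $j(y)\in J^\ell$ be the jet of $F(\cdot,y)$ at $a$. Then $j$ is polynomial, of multidegree $\leq\ka$. For $g$ outside a proper algebraic subset of $J^\ell$, the mapping $j+g$ is transverse to all strata. Choose $G$ whose jet $g$ at $a$ lies outside this subset. Then $j_t:=j+tg$ is transverse to all strata, for small $t\neq0$. In particular, $j_t$ misses $\{\nu_0=\ell+1\}$. The Euler obstruction commutes with transverse pull-back. So, for $y$ near $b$ and small $t\ne0$,
\[
\nu_G(a,y,t)\ =\ \nu_0(j_t(y))\ =\ \sum_Sc_S\Eu_{Z_{S,t}}(y)\ ,\qquad Z_{S,t}:=j_t^{-1}(\overline S)\ .
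\]
By \eqref{eq:mu} and Lemma \ref{lem:polar}, $\mu\leq\sum_S|c_S|\pd(Z_{S,t})$.

The points $(y,\eta)$ counted by $\pd_i(Z_{S,t})$ satisfy $j_t(y)\in S$. By transversality, $\eta=\zeta\circ dj(y)$ for a unique covector $\zeta$ conormal to $S$. The pairs $(y,\zeta)$ are isolated solutions of the system formed by the condition $(j_t(y),\zeta)\in T^*_{\overline S}$ and $n$ affine equations in $y$ and $\zeta\circ dj(y)$. This system has multidegree $\leq c\ka$ in $y$ and degree $\leq c$ in $\zeta$, where $c$ depends only on $m$ and $n$. B\'ezout's theorem completes the proof.
\end{proof}

\section{Ideals of relations with variable coefficients}

In this section, $\K=\C$. Let $A=\C[X]$, and let $A_k\subset A$ be the image of the polynomials of degree $\leq k$. Since $M$ is connected, $A$ is a domain, and it embeds in the ring of germs at any point of $M$. The dimension of $A_k$ has order of growth $k^d$.

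Let $K$ be an algebraic closure of the field of meromorphic functions on $M$. The derivations $\partial_i=\partial/\partial x_i$ extend to $K$. They act through the first factor on the domain $R:=K\otimes_\C A$, and they preserve $R_k:=K\otimes_\C A_k$. Let $\fn\subset R$ be the kernel of the $K$-algebra homomorphism $R\to K$, $y\mapsto\vp$. Thus $\fn$ is the ideal of relations among the components of $\vp$ with coefficients in $K$. Since $\fn\cap A=0$, the local ring $R_\fn$ is regular, of dimension $d$.

Let $\fp$ be a prime ideal, $0\neq\fp\subset\fn$. Let $L$ be the field of fractions of $R/\fp$, and denote classes modulo $\fp$ by a bar. By Leibniz's rule,
\[
P\ \mapsto\ \sum_\al\overline{\partial^\al P}\ \frac{t^\al}{\al!}
\]
is a ring homomorphism $R_\fp\to L[\![t_1,\dots,t_m]\!]$. Let $v_\fp(P)$ be the order of this series. Then $v_\fp\leq v_\fn$ on $R$. If $v_\fp(P)\geq q$, let $\ini_qP$ be the homogeneous part of degree $q$. In that case, $\ini_q(fP)=\bar f\ini_qP$, for all $f\in R_\fp$.

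\subsection{Generic order of vanishing}
Set $\omega(k):=\min_{a\in M}\omega(a,k)$. Then $1\leq\omega(k)<\infty$.

\begin{lemma}\label{lem:generic}
We have $\omega(a,k)=\omega(k)$ outside a proper closed analytic subset of $M$, and $\omega(k)=\max\{v_\fn(P)\colon P\in R_k\setminus\{0\}\}$.
\end{lemma}

\begin{proof}
Let $\{e_j\}$ be a basis of $A_k$. Then $\omega(a,k)\geq T$ if and only if the columns of the matrix $(\partial^\al(e_j\circ\vp))_{|\al|<T,\,j}$ are dependent at $a$. This gives the first assertion. Define $D^\al\colon R_k\to K$ by $D^\al(\sum c_je_j)=\sum c_j\partial^\al(e_j\circ\vp)$. It follows also that $\omega(k)\geq T$ if and only if some $P\in R_k\setminus\{0\}$ satisfies $D^\al P=0$, $|\al|<T$. On the other hand, $v_\fn(P)\geq T$ means that $D^0\partial^\be P=0$, $|\be|<T$. We have
\[
\partial_i(D^\al P)\ =\ D^\al(\partial_iP)+D^{\al+(i)}P\ ,
\]
where $(i)$ is the $i$th unit multi-index. So each of the two conditions on $P$ is equivalent to the vanishing of all $D^\al\partial^\be P$, $|\al|+|\be|<T$.
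\end{proof}

\begin{definition}
Let $c(\fp)$ be the height of $\fp$. Set
\[
E(\fp)\ :=\ \Big\{g\in L^m\colon\ \sum_ig_i\,\overline{\partial_iP}=0\ \text{ for all }P\in\fp\Big\}\ ,\qquad s(\fp)\ :=\ m-\dim_LE(\fp)\ .
\]
\end{definition}

Thus $s(\fp)$ is the dimension of the $L$-span of the linear forms $\ini_1P$, $P\in\fp$. Since $R_\fp$ is regular, $s(\fp)\leq c(\fp)$. If $s(\fp)$ were zero, then $\fp$ would be stable under all $\partial_i$, and $v_\fn$ would be infinite on $\fp$, contrary to Lemma \ref{lem:generic}. So we can define
\[
\theta'\ :=\ \max_{0\neq\fp\subset\fn}\ c(\fp)/s(\fp)\ .
\]
If $v_\fp(P)\geq q$, then $\partial^\be P\in\fp$ whenever $|\be|=q-1$. Hence
\begin{equation}\label{eq:invariant}
(g\cdot\partial_t)\ini_qP\ =\ 0\ ,\qquad g\in E(\fp)\ ,
\end{equation}
where $g\cdot\partial_t=\sum g_i\,\partial/\partial t_i$.

\begin{lemma}\label{lem:upper}
For all $k\geq1$, $\ \omega(k)\leq d^2(\deg X)\,k^{\theta'}$.
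\end{lemma}

\begin{proof}
Let $T=\omega(k)$, and take $P\in R_k$ with $v_\fn(P)=T$. Put $\gamma=\lfloor(T-1)/d\rfloor$. For $0\leq i\leq d$, let $I_i$ be the ideal generated by the $\partial^\al P$, $|\al|\leq i\gamma$. Then $0\neq I_0\subset\dots\subset I_d\subset\fn$. The heights of the $d+1$ ideals $I_iR_\fn$ lie between $1$ and $d$, so two consecutive heights are equal. Hence some prime $\fp\subset\fn$ is minimal over both $I_i$ and $I_{i+1}$, for some $i$. Write $c=c(\fp)$ and $s=s(\fp)$. We estimate the length $\lambda$ of $R_\fp/I_iR_\fp$ in two ways.

Take $c$ generic $K$-linear combinations of the generators of $I_i$. They have degree $\leq k$, and they form a system of parameters of the regular local ring $R_\fp$. So $\lambda\leq k^c\deg X$, by B\'ezout's inequality \cite[\S12.3]{Fu}.

Since $I_{i+1}\subset\fp$, we have $v_\fp>\gamma$ on $I_iR_\fp$. Choose $f_1,\dots,f_s\in\fp$ such that the $\ini_1f_j$ are independent. The monomials of degree $q$ in the $f_j$ have independent images under $\ini_q$. Summing over $q\leq\gamma$, we get
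\[
\lambda\ \geq\ \binom{\gamma+s}{s}\ \geq\ \Big(\frac{\gamma+1}{s}\Big)^s\ \geq\ \Big(\frac{T}{d^2}\Big)^s .
\]
Therefore $T\leq d^2(\deg X)\,k^{c/s}$.
\end{proof}

\subsection{Extremal ideals and foliations}
The space $E(\fp)$ may vary along the variety of $\fp$. The next lemma says that it does not, when $\fp$ is extremal.

\begin{lemma}\label{lem:constant}
Suppose that $c(\fp)/s(\fp)=\theta'>1$. Then $E(\fp)$ is spanned by vectors in $K^m$.
\end{lemma}

\begin{proof}
Write $c,s,E$ for $c(\fp),s(\fp),E(\fp)$. Let $Z\subset K^n$ be the variety of $\fp$, and let $\overline R_k$ be the image of $R_k$ in $R/\fp$. Then $\dim_K\overline R_k=O(k^{d-c})$.

Suppose that the conclusion is false. The space $E$ is spanned by vectors $g\in(R/\fp)^m$. Each such $g$ lies in the $L$-span of its values at the nonsingular points of $Z$. So there are $g\in E\cap(R/\fp)^m$ and a nonsingular point $z\in Z$ such that $u_1:=g(z)\in K^m$ does not belong to $E$.

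Let $P\in R_k$, $v_\fp(P)\geq q$, and let $f=\ini_qP$. Put $b=k\deg Z$. By \eqref{eq:invariant},
\[
(u_1\cdot\partial_t)^{b+1}f\ =\ ((u_1-g)\cdot\partial_t)^{b+1}f\ .
\]
The coefficients of the left-hand side belong to $\overline R_k$. Those of the right-hand side have order $>b$ at $z$. By B\'ezout's theorem, a nonzero element of $\overline R_k$ has order $\leq b$ at $z$. Hence both sides are zero.

Choose $u_2,\dots,u_s\in K^m$ so that $u_1,\dots,u_s$ induce a basis of $L^m/E$. By \eqref{eq:invariant}, $f$ is determined by the form $f(\tau_1u_1+\dots+\tau_su_s)$. This form has coefficients in $\overline R_k$, and we have just seen that its degree in $\tau_1$ is at most $b$. There are at most $(b+1)T^{s-1}$ such monomials in $\tau$ of degree $<T$. Summing over $q<T$, we see that $\{v_\fp\geq T\}$ has codimension at most $(b+1)T^{s-1}\dim_K\overline R_k$ in $R_k$.

If $T=\omega(k)+1$, then this subspace is zero, by Lemma \ref{lem:generic}. Moreover, $T=O(k^{c/s})$, by Lemma \ref{lem:upper}. Therefore
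\[
\dim A_k\ =\ O\big(k^{1+(s-1)c/s+d-c}\big)\ =\ O\big(k^{d+1-c/s}\big)\ .
\]
This is impossible, since $c/s>1$.
\end{proof}

\begin{lemma}\label{lem:foliation}
$\theta'\leq\theta(\vp)$.
\end{lemma}

\begin{proof}
Since $\theta(\vp)\geq1$, we can assume that $\theta'>1$. Take $\fp$ as in Lemma \ref{lem:constant}, and keep the notation of its proof. We identify $E\cap K^m$ with the space of vector fields $\xi=\sum g_i\partial_i$, $g_i\in K$, such that $\xi\fp\subset\fp$. This space is closed under the Lie bracket, and it has dimension $m-s$, by Lemma \ref{lem:constant}.

A basis $\{\xi_j\}$ of this space, and generators of $\fp$, are defined over a finite extension $K'$ of the field of meromorphic functions on $M$. We embed $K'$ in the field of meromorphic functions on a small connected open set $U\subset M$. By the Frobenius theorem, we can assume that $U$ is a polydisc with coordinates $(u,w)\in\C^{m-s}\times\C^s$, and that the $\xi_j$ span the tangent spaces of the fibres of $\sigma(u,w):=w$.

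Fix $k$ and a basis of $A_k$. The subspace $\fp\cap R_k$ is defined over $K'$, and is stable under the $\xi_j$. Let $P$ belong to its reduced echelon basis. Then $\xi_jP$ lies in the subspace, and all its pivot entries vanish, so $\xi_jP=0$. Thus the coefficients of $P$ are meromorphic functions of $w$ alone. Since $\fp\subset\fn$, the echelon basis gives independent elements of $A_k$ that vanish on $\vp(\sigma^{-1}(w))$, for all $w$ in a dense set. For these $w$, the restriction of $A_k$ to $\vp(\sigma^{-1}(w))$ has dimension at most $\dim_K\overline R_k$. By semicontinuity of rank, the same is true for all $w$. Letting $k\to\infty$, we get $e(\sigma)\leq d-c$. Hence $\theta(\vp)\geq c/s$.
\end{proof}

\section{Proofs of the main theorems}

In the following lemma, we use the maximum norm on $\R^m$.

\begin{lemma}\label{lem:volume}
Let $M\subset\R^m$ be a bounded open set (not necessarily connected), and let $\vp\colon M\to\R^n$ be a definable $\cC^1$ mapping. Fix $\ka$. Let $B_\rho$ be the set of $x\in\R^m$ such that some system $P\circ\vp=0$ of multidegree $\leq\ka$ has more than $C_0[\ka]$ nondegenerate solutions at distance $<\rho$ from $x$. Then the volume of $B_\rho$ is $O(\rho)$, as $\rho\to0$.
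\end{lemma}

\begin{proof}
We can assume that $M\subset[1/4,3/4]^m$. Put $\mu=C_0[\ka]+1$. By definable choice, for $x\in B_\rho$, there are a system $P_x$ and distinct nondegenerate solutions $z_1(x),\dots,z_\mu(x)$ of $P_x\circ\vp=0$, all definable in $(x,\rho)$, such that $|z_i(x)-x|<\rho$. Let $\Omega_\rho$ be the set of points of the open set $B_\rho$ near which these data are $\cC^{n+1}$ in $x$. The sets $E_\rho:=\overline{B_\rho}\setminus\Omega_\rho$ form a definable family, and have dimension $<m$. Set
\[
F_\rho(x,y)\ :=\ P_x(y)\ ,\qquad x\in\Omega_\rho\ .
\]

Let $\rho=1/(4N)$, and let $\cQ$ be the set of $N$-cubes whose closures lie in $\Omega_\rho$. Consider $Q\in\cQ$. By Sard's theorem, there is a point $z$, at distance $<\rho$ from the centre of $Q$, that is a regular value of every $z_i|_Q$. The mapping $x\mapsto z+x-z_i(x)$ takes $\overline Q$ into $Q$. By Brouwer's theorem, it has a fixed point $x^i\in Q$, so that $z_i(x^i)=z$. The points $x^1,\dots,x^\mu$ are distinct, because $z_i(x)\neq z_j(x)$ if $i\neq j$.

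Put $y_Q=\vp(z)$. We have $F_\rho(x,\vp(z_i(x)))\equiv0$. Hence $F_\rho(x^i,y_Q)=0$, and differentiation gives
\[
\frac{\partial F_\rho}{\partial x}(x^i,y_Q)\ =\ -\,d(P_{x^i}\circ\vp)(z)\circ dz_i(x^i)\ .
\]
The right-hand side is invertible. So $F_\rho(\cdot,y_Q)$ has at least $\mu$ nondegenerate zeros in $Q$. By Lemma \ref{lem:rolle},
\[
\mu\,\#\cQ\ \leq\ (\mu-1)\,\#\cQ+C'N^{m-1}\ ,
\]
where $C'$ is independent of $N$. Thus $\#\cQ\leq C'N^{m-1}$. Every other closed $N$-cube that meets $B_\rho$ also meets $E_\rho$. By Lemma \ref{lem:cubes}, $B_\rho$ is covered by $O(N^{m-1})$ closed cubes of side $1/N$. Since $B_\rho$ increases with $\rho$, the lemma follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main1}}]
In the definable case, we first include in $\Sigma_k$ a closed nowhere dense definable set outside which $\vp$ is $\cC^3$. Let $\ka$ be given by Lemma \ref{lem:noether}, and consider
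\[
\tilde\vp:=(\vp,\,x,\,d\vp)\ ,\qquad \tilde\ka:=(2\ka;\ 2,\dots,2;\ 1,\dots,1)\ .
\]
Then $C_0(m,n+m+mn)[\tilde\ka]=Ck^d$, where $C$ depends only on $m$ and $X$. We also include in $\Sigma_k$ each point such that every neighbourhood contains more than $Ck^d$ nondegenerate solutions of some system $P\circ\tilde\vp=0$ of multidegree $\leq\tilde\ka$. The resulting set is closed, and subanalytic or definable. By Lemma \ref{lem:volume}, applied to $\tilde\vp$ on small balls, it has measure zero. Every other point has an open neighbourhood $U$ in which all such systems have at most $Ck^d$ nondegenerate solutions. This gives (1).

For (2), we follow \cite{Mi}. Let $B$ be the Euclidean ball of centre $x_0$ and radius $\rho$. Replace the equations of $Z$ by polynomials $P_i$ of multidegree $\leq\ka$ that agree with them on $X$. Set
\[
g:=\ve^{-1}\sum_i(P_i\circ\vp)^2+\|x-x_0\|^2\ ,\qquad Y:=\{x\in U\colon g(x)\leq\rho^2+\eta\}\ .
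\]
Let $\ve$ and $\eta$ decrease to $0$ along sequences such that $\rho^2+\eta$ is a regular value of $g$. For small $\eta$, the sets $Y$ are compact manifolds with boundary, and they decrease to $B\cap\vp^{-1}(Z)$. After a generic rotation, $x_1$ is a Morse function on $\partial Y$. Its critical points are nondegenerate solutions of
\[
g-\rho^2-\eta\ =\ \partial_2g\ =\ \cdots\ =\ \partial_mg\ =\ 0\ ,
\]
which is a system of multidegree $\leq\tilde\ka$ in $\tilde\vp$. So the sum of the Betti numbers of $\partial Y$ is at most $Ck^d$. The same bound holds for $Y$, by Alexander duality, and then for $B\cap\vp^{-1}(Z)$, by continuity of \v{C}ech cohomology.
\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that $\vp$ is analytic, of generic rank $m$, and let $U\subset M$ be any nonempty open set. The functions $P\circ\vp$, $\deg P\leq j$, form a space of dimension $h\geq\binom{j+d}{d}$. We can choose points $a_1,\dots,a_h\in U$ at which $\vp$ is an immersion, and polynomials $L_i$ of degree $\leq j$, such that $L_i(\vp(a_l))=\delta_{il}$. Choose linear mappings $\Lambda_i\colon\K^n\to\K^m$ with $\Lambda_i\circ d\vp(a_i)$ invertible. Then $P=\sum_iL_i(y)^2\Lambda_i(y-\vp(a_i))$ has degree $\leq2j+1$, and each $a_i$ is a nondegenerate zero of $P\circ\vp$. So the order $k^d$ in Theorem \ref{thm:main1}(1) is always attained.
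\end{remark}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main2}}]
Fix $k$ and $\mu\geq1$, and let $\ka$ be given by Lemma \ref{lem:noether}. Let $\mathbb P$ be the projective space of systems of multidegree $\leq\ka$. The pairs $(a,P)$ such that $P\circ\vp$ has multiplicity exactly $\mu$ at $a$ form a difference $W$ of closed analytic subsets of $M\times\mathbb P$. Suppose that the projection of $W$ lies in no countable union of proper closed analytic subsets of $M$. It is enough to prove that $\mu\leq C_1[\ka]$.

By Remmert's proper mapping theorem, the closure of some irreducible component of $W$ projects onto $M$. So $W$ has a holomorphic section $x\mapsto P_x$ over some open set $U$. Put $F(x,y):=P_x(y)$ and $f(x,z):=F(x,\vp(z))$. Let $a\in U$. For every $x$, the mapping $f(x,\cdot)$ has multiplicity $\mu$ at $z=x$. By conservation of the number of zeros, $f$ vanishes near $(a,a)$ only on the diagonal. Hence the mappings
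\[
u\ \mapsto\ f(a-\tau u,\ a+(1-\tau)u)\ ,\qquad 0\leq\tau\leq1\ ,
\]
have no zero other than $u=0$ in a fixed small ball, and they all have the same local degree. Comparing $\tau=0$ and $\tau=1$, we see that $F(\cdot,\vp(a))$ has multiplicity $\mu$ at $a$. Lemma \ref{lem:euler} now gives $\mu\leq C_1[\ka]$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $\K=\C$, and let $\sigma\colon U\to\C^p$ be a submersion as in the definition of $\theta(\vp)$. Then there exists $c>0$ such that $\omega(k)\geq c\,k^{(d-e(\sigma))/p}$, for all $k\geq1$.
\end{lemma}

\begin{proof}
We can assume that $U$ is a polydisc with coordinates $(u,w)$, and that $\sigma=w$. Let $\lambda(u,w)\in A_k^*$ be evaluation at $\vp(u,w)$. Let $h=h(k)$ be the maximum over $w$ of the dimension of the span of $\{\lambda(u,w)\}_u$. It is attained on a dense open set. By Baire's theorem, some $w_0$ attains it for all $k$. Hence $h(k)=O(k^{e(\sigma)})$.

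Choose $u^1,\dots,u^h$ such that the $\lambda(u^i,w_0)$ are independent. For $w$ near $w_0$, Cramer's rule gives $\lambda(u,w)=\sum_ia_i(u,w)\lambda(u^i,w)$, with holomorphic coefficients $a_i$. Suppose that $hT^p<\dim A_k$. For each $w_1$ near $w_0$, there is then $P\in A_k\setminus\{0\}$ such that the $h$ functions $P(\vp(u^i,w))$ have order $\geq T$ at $w_1$. It follows that $P\circ\vp$ has order $\geq T$ at every point $(u,w_1)$. So $\omega(a,k)\geq T$ on an open set, and $\omega(k)\geq T$, by Lemma \ref{lem:generic}. Therefore $h(k)(\omega(k)+1)^p\geq\dim A_k$. Since $\omega(k)\geq1$, the lemma follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main3}}]
At a general point $a$, we have $\omega(a,k)=\omega(k)$ for all $k$, by Lemma \ref{lem:generic}. The lower bound is Lemma \ref{lem:lower}, and the upper bound follows from Lemmas \ref{lem:upper} and \ref{lem:foliation}. The assertion about $\Phi$ follows from \eqref{eq:cone}.
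\end{proof}

\begin{remark}\label{rem:examples}
The exponent $\theta$ is not determined by $d$ and $r$. For a ruled surface $\vp(u,w)=\al(w)+u\be(w)$ of generic rank $2$, the rulings give $\theta=d-1$.

On the other hand, let $\vp=(e^{\lambda_1},\dots,e^{\lambda_n})$, $n\geq m$, where the $\lambda_i$ are linear forms on $\C^m$ whose coefficients are algebraically independent over $\Q$. Then $d=n$ and $r=m$. Let $V$ be a connected submanifold of codimension $p<m$. Let $j$ be the dimension of the space of rational combinations of the $\lambda_i$ that are constant on $V$. By the choice of the coefficients, $j\leq p$, and $V$ lies in an affine subspace of dimension $m-j$. By Ax's theorem \cite{Ax}, the functions $\lambda_i,e^{\lambda_i}$ have transcendence degree at least $(n-j)+\dim V$ on $V$. So the Zariski closure of $\vp(V)$ has dimension at least $n-p$. Hence the maximum that defines $\theta$ is attained for $p=m$, and $\theta=n/m$.
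\end{remark}

\end{document}
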